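\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{On dense lattices in large dimensions:\\ An approach through affine symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every sufficiently large dimension $D$ there is a lattice packing of spheres with density at least $D^{2+c/\ln\ln D}\,2^{-D}$, where $c>0$ is an absolute constant. The best previous bound was of order $D^2\ln\ln D\,2^{-D}$. The gain exceeds every power of $\ln D$, so an upper bound conjectured by Venkatesh does not hold. We average over lattices that are invariant under a product of affine groups of prime fields. Most of the work goes into showing that, for a suitable ensemble, the terms of Rogers' formula that come from linearly dependent vectors are negligible. We also show that the Poisson approximation greatly underestimates the probability of finding such a dense lattice.
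\end{abstract}

\section{Introduction}

This paper is about the maximal density of a lattice packing of equal spheres when the dimension $D$ is large. We use the notation of Parisi \cite{PARISI}. Among the lattices of unit covolume, $\R_M$ is the largest possible length of the shortest nonzero vector, and $V_D(R)$ is the volume of the ball of radius $R$. The maximal density is then $2^{-D}V_D(\R_M)$.

Parisi approached $\R_M$ through Rogers' formula for the moments of the number of lattice points in a ball. The leading terms give a Poisson law, and he identified the remaining terms, which come from linear dependencies, as the obstacle to going further. The lower bound derived in his paper is that of Minkowski and Hlawka, $V_D(\R_M)\ge2$.

Better bounds on $V_D(\R_M)$ are known. Rogers \cite{ROGERS} obtained the order $D$. Venkatesh \cite{VENK} used cyclotomic symmetries to reach $D\ln\ln D$ in infinitely many dimensions. Klartag \cite{KLARTAG} reached $D^2$ by a random deformation of the metric. Abuya, Gargava and Zhao \cite{AGZ} combined the two ideas and obtained $D^2\ln\ln D$ in infinitely many dimensions, and Gargava, Gr\"obner and Simkin \cite{GGS} extended this to all large $D$. This was also the best bound for packings that need not be lattices. As recorded in \cite{AGZ}, Venkatesh has conjectured that $V_D(\R_M)\le D^2(\ln D)^{O(1)}$. The following result disproves that conjecture.

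\begin{theorem}
For every sufficiently large $D$,
\[
V_D(\R_M)\ \ge\ D^{\,2+c/\ln\ln D},\qquad c=1/50000 .
\]
\end{theorem}

We have not optimized $c$, and the dimension from which the proof applies is very large. The gain is subexponential, so the exponential rate of the maximal density remains open.

The source of the gain is easy to describe. Suppose that a finite group $G$ acts on the lattice by isometries. An invariant deformation of the metric has to avoid only one point of each orbit. The number of deformation parameters, multiplied by $|G|$, is about $\Omega D^2/2$, where
\begin{equation}
\Omega=\sum_{g\in G}\left(\frac{\Tr g}{D}\right)^2. \label{OMEGA}
\end{equation}
One may therefore hope to empty a volume of order $\Omega D^2$. This is the mechanism of \cite{AGZ,GGS}, where $G$ is cyclic and $\Omega$ is of order $\ln\ln D$. Now take the maps $a\mapsto ha+b$ of $\F_q$, with $h$ a nonzero square, and let them permute the coordinates of $\Z^q$. Almost all of them have a fixed point, and $\Omega$ is close to $3/2$. For a product of $m$ such groups, $\Omega$ is exponential in $m$.

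The difficulty is that this action is far from free. Infinitely many special subspaces survive any averaging that respects the symmetry, and each could contain exponentially many short vectors. They correspond to the linearly dependent terms in Rogers' formula. For a cyclic group there are only finitely many such subspaces, and in \cite{GGS} they are suppressed by gluing and rescaling the components of the representation. We borrow that device, together with the padding that makes every dimension available. Group rings of cyclic groups had been used earlier in \cite{GZ}, and nonabelian groups acting freely in \cite{GARGAVA}. What is new here is the choice of the group and of the lattice, and the estimate of the determinants of all the special subspaces.

Section 2 fixes the notation and section 3 lists the results that we quote. In section 4 we compute heights of subspaces of a cyclotomic field and prove a basic inequality for them. In section 5 we study when this inequality is nearly an equality. The lattice is constructed in section 6, and the theorem is proved in section 7. In the last section we compare the result with the Poisson approximation. An appendix contains the proof of a combinatorial lemma.

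\section{Some definitions}

Throughout, $D$ is large, $o(1)$ refers to $D\to\infty$, and implied constants are absolute. We put
\[
m=\left\lfloor\frac{\ln D}{4000\ln\ln D}\right\rfloor,\qquad X=m^{20},\qquad \theta=m^{-2},\qquad [m]=\{1,\dots,m\}.
\]
We fix primes $q_1,\dots,q_m$ in $[X/\ln^3X,\,X]$ and write $t_i=(q_i-1)/2$. We require that
\begin{itemize}
\item no $t_i$ has a prime factor smaller than $m^4$;
\item the $2m$ numbers $q_i,t_i$ are pairwise coprime.
\end{itemize}
Their existence is shown in the next section. For $I\subset[m]$ let $Q_I=\prod_{i\in I}q_i$, and let $Q=Q_{[m]}$. We have
\begin{equation}
Q^2\le D^{1/100},\qquad \sum_i\frac{\ln q_i}{q_i}=o(m^{-18}). \label{SIZES}
\end{equation}

Let $\zeta_i$ be a primitive $q_i$-th root of unity and $\pi_i=1-\zeta_i$. The field $K=\bigotimes_i\Q(\zeta_i)$ has degree $d=\prod_i(q_i-1)$, ring of integers $\OO=\bigotimes_i\Z[\zeta_i]$ and Galois group $\Gamma=\prod_i\F_{q_i}^*$. We give it the quadratic form $\Tr_{K/\Q}(x\bar x)$. The squares form a subgroup $H\subset\Gamma$ of order $\prod_it_i$, and we call its fixed field $F$.

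Let $G_i$ be the group of maps $a\mapsto ha+b$ of $\F_{q_i}$ with $h$ a nonzero square. It acts on $\Q(\zeta_i)$ by $\zeta_i^a\mapsto\zeta_i^{ha+b}$. The group $G=\prod_iG_i$ has odd order $\prod_iq_it_i\le D^{1/100}$, and it acts faithfully on $K$ by $F$-linear isometries.

If we \emph{omit} the primes with index in $I$, we get objects $K_I,\OO_I,F_I,d_I$. Thus $K_\emptyset=K$ and $K_{[m]}=\Q$. We let $G_i$ act trivially on $K_I$ for $i\in I$. The $K_I$ are then pairwise inequivalent irreducible rational representations of $G$, and the commutant of $K_I$ is $F_I$.

For a Euclidean lattice $L$ and a rational subspace $W$, we write $\Delta(L,W)$ for the logarithm of the Gram determinant of $L\cap W$, with $\Delta(L,0)=0$. A \emph{standard ideal} is an ideal
\[
\fa=\prod_i\pi_i^{j_i}\,\OO,\qquad 0\le j_i\le q_i-2 .
\]
Standard ideals are $G$-invariant. They are tensor products of Craig's lattices \cite{CS}. For a $\Q$-subspace $W\subset K$ of dimension $k$ we define
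\[
h_\fa(W)=\Delta(\fa,W)-\frac kd\,\Delta(\fa,K).
\]
This quantity does not change if the form is rescaled. Its average over all standard ideals is denoted by $\bar h(W)$. Dimensions are always taken over $\Q$. The same definitions apply to each $K_I$.

Finally, $v$ runs over the places of $K$. The absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $n_v=[K_v:\Q_v]/d$. The product formula reads $\sum_vn_v\ln|\lambda|_v=0$, and the Weil height is $\hgt(\lambda)=\sum_vn_v\ln\max(1,|\lambda|_v)$.

\section{Some known results}

Besides Minkowski's theorems and elementary algebraic number theory, the proof uses the following facts.

\begin{itemize}
\item \emph{Primes} \cite[Lemma 1]{HB}. There are at least a constant times $X/\ln^2X$ primes $q\le X$ such that $t=(q-1)/2$ has no prime factor below $t^{1/4}$.

We discard those below $X/\ln^3X$ and choose the $q_i$ one at a time. Each $q_it_i$ has $O(1)$ prime factors, all larger than $X^{1/5}=m^4$, so each choice excludes $O(X^{4/5})$ candidates. Since $m=X^{1/20}$, the primes of section 2 exist.

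\item \emph{Heights in abelian fields} \cite{AD}. If $\lambda\neq0$ lies in an abelian extension of $\Q$ and is not a root of unity, then $\hgt(\lambda)\ge(\ln5)/12$.

\item \emph{Semistability} \cite{GRAYSON}. The canonical filtration of a Euclidean lattice is preserved by its isometries. If they act irreducibly over $\Q$, the filtration is trivial and no sublattice has a smaller determinant per dimension than the whole lattice. In our case this gives
\begin{equation}
h_\fa(W)\ge0 . \label{SEMI}
\end{equation}

\item \emph{Rogers' formula over a number field} \cite[Theorem 1.2]{KIM}. Let $\mathbb A$ be the adeles of a number field $E$ and let $1\le r<n$. Draw $g$ from the invariant probability measure on $GL_n(E)\backslash\{g\in GL_n(\mathbb A):|\det g|=1\}$. For integrable $\varphi$,
\begin{equation}
\E\sum_{\substack{x_1,\dots,x_r\in E^n\\ \text{independent}}}\varphi(x_1g,\dots,x_rg)=\int_{\mathbb A^{nr}}\varphi , \label{ROG}
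\end{equation}
where $\mathbb A/E$ has measure one.

\item \emph{The Khatri--\v Sid\'ak inequality} \cite{SIDAK}. The centered Gaussian measure of a finite intersection of symmetric slabs is at least the product of their measures.

\item \emph{Two tail bounds.} A chi-square variable with $N$ degrees of freedom is below $N-2\sqrt{Nz}$ with probability at most $e^{-z}$ \cite[Lemma 1]{LM}. A $2$-Lipschitz function on the unit sphere of $\mathbb R^D$ differs from its mean by more than $z$ with probability $O(e^{-c'Dz^2})$, where $c'>0$ is absolute \cite{LEDOUX}.
\end{itemize}

\section{Some simple computations}

In this section $W\subset K$ is any $\Q$-subspace of dimension $k$. Everything holds equally for the fields $K_I$.

\subsection{The dependence on the ideal}

Let $\nu_i(W,j)$ be the dimension over $\F_{q_i}$ of the image of $W\cap\OO$ in $\OO/\pi_i^j\OO$. The index of $W\cap\fa$ in $W\cap\OO$ is $\prod_iq_i^{\nu_i(W,j_i)}$, so
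\begin{equation}
h_\fa(W)=h_\OO(W)+\sum_i2\ln q_i\left(\nu_i(W,j_i)-\frac{kj_i}{q_i-1}\right). \label{IDEAL}
\end{equation}
Subtract from the $i$-th summand its average over $j_i$, and call the result $b_i(W,j_i)$. Then
\begin{equation}
h_\fa(W)=\bar h(W)+\sum_ib_i(W,j_i). \label{SPLIT}
\end{equation}
The $b_i$ vanish for $W=0$ and $W=K$, and they do not change if $W$ is multiplied by a root of unity. If $W_1\subset W$ has dimension $k_1$, then $0\le\nu_i(W,j)-\nu_i(W_1,j)\le k-k_1$. Hence
\begin{equation}
|b_i(W,j)-b_i(W_1,j)|\le4(k-k_1)\ln X . \label{LIP}
\end{equation}

We shall need the example $W=K^A$, the fixed field of a subgroup $A\subset H$. Since the $t_i$ are coprime, $A$ is a product of subgroups of the $\F_{q_i}^*$, of orders $a_i\mid t_i$. The ramification index of $K/K^A$ at $q_i$ is $a_i$, and $\nu_i(K^A,j)=ka_i\lceil j/a_i\rceil/(q_i-1)$. The number $a_i\lceil j/a_i\rceil-j$ is uniformly distributed on $\{0,\dots,a_i-1\}$ and is largest at $j=1$. Therefore, for all $j$,
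\begin{equation}
|b_i(K^A,j)|\le b_i(K^A,1)=k\,\frac{(a_i-1)\ln q_i}{q_i-1}. \label{FIXED}
\end{equation}

\subsection{The average over the ideals}

Take a basis $x_1,\dots,x_k$ of $W$. For a $k$-element set $S\subset\Gamma$ put $p_S=\det(\sigma x_l)_{\sigma\in S,\,l\le k}$. Let $\|p\|_v$ be the Euclidean norm of the vector $(p_S)$ at an infinite place, and its maximum norm at a finite place. The next lemma identifies $\bar h$ with twice the logarithm of a height in the sense of Schmidt \cite{SCHMIDTH}.

\begin{lemma}\label{WEIL}
We have $\bar h(W)=2\sum_vn_v\ln\|p\|_v$.
\end{lemma}

\begin{proof}
By the product formula the right side does not depend on the basis, so we take a basis of $W\cap\OO$. The infinite places contribute $\Delta(\OO,W)$, by the Cauchy--Binet formula. At a finite place not dividing $Q$ we have $\|p\|_v=1$, because the basis extends to a basis of $\OO$, whose discriminant is a unit there.

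Let $v$ divide $q=q_i$. Write $\pi=\pi_i$ and $\OO'=\OO_{\{i\}}$, so that $\OO/\pi\OO=\OO'/q\OO'$. The space $(W\cap\OO)/q$ embeds in $\OO/\pi^{q-1}\OO$. After a change of basis that is invertible modulo $q$, we may assume that $x_l=\pi^{r_l}y_l$ with $0\le r_l\le q-2$, and that the $y_l$ with a common value of $r_l$ are independent over $\F_q$ modulo $\pi$. Then $\nu_i(W,j)=\#\{l:r_l<j\}$.

Choose $y_l'\in\OO'$ congruent to $y_l$ modulo $\pi$. For $\sigma=(a,\sigma')$ with $a\in\F_q^*$ we have
\[
\pi^{-r_l}\sigma x_l\equiv a^{r_l}\,\sigma'y_l'\pmod\pi .
\]
These $k$ vectors, indexed by $\sigma$, are independent over the residue field of $v$. Indeed the functions $a^r$ are independent for $0\le r\le q-2$, and the discriminant of $\OO'$ is prime to $q$. So the places above $q$ contribute $-2\ln q\sum_lr_l/(q-1)$.

On the other side, the average of the $i$-th summand in (\ref{IDEAL}) is
\[
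k\,\frac{q-2}{q-1}\ln q-\frac{2\ln q}{q-1}\sum_lr_l .
\]
Since $\Delta(\OO,K)=d\sum_i\frac{q_i-2}{q_i-1}\ln q_i$, the two sides agree.
\end{proof}

\subsection{Counting the bases}\label{COUNT}

Assume $k\ge1$. We regard each $\sigma\in\Gamma$ as a $K$-linear form on $K\otimes_\Q W$. These forms define a matroid of rank $k$ on $\Gamma$, whose bases are the sets $S$ with $p_S\neq0$. Let $\N(W)$ be the number of bases. Since $p_{\sigma S}=\pm\sigma(p_S)$, the matroid is invariant under translations.

At a finite place, $\|p\|_v^2$ is at least the geometric mean of the $|p_S|_v^2$ over the bases. At an infinite place it is at least $\N(W)$ times this mean. The product formula gives
\begin{equation}
\bar h(W)\ge\ln\N(W). \label{AMGM}
\end{equation}

Consider now any matroid of rank $k\ge1$ on $\rho k$ elements that has a transitive group of automorphisms. A uniformly random basis contains a given element with probability $1/\rho$, and it meets a set $Y$ in at most $\rk Y$ elements. Hence
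\begin{equation}
\delta(Y):=\rk Y-|Y|/\rho\ \ge\ 0 . \label{DEFECT}
\end{equation}
Give the elements independent exponential arrival times of mean $\rho$. Let $Y_s$ be the set that has arrived by time $s$, and let $Z_s$ be its closure in the matroid.

\begin{lemma}\label{BASES}
The number $\N$ of bases of such a matroid satisfies
\[
\ln\N\ge k\ln\rho+\int_0^\infty\E\,\delta(Z_s)\,ds\ \ge\ k\ln\rho .
\]
\end{lemma}

\begin{proof}
The arrivals that raise the rank form a random ordered basis. Let $\delta_j$ be the value of $\delta(Z_s)$ while the rank is $j$. The next basis element is uniform among the $\rho(k-j+\delta_j)$ elements outside $Z_s$, and the mean waiting time for it is $1/(k-j+\delta_j)$. The entropy of the ordered basis is at most $\ln(k!\,\N)$. Thus
\[
\ln\N-k\ln\rho\ge\E\sum_{j<k}\ln\Big(1+\frac{\delta_j}{k-j}\Big)\ge\E\sum_{j<k}\frac{\delta_j}{k-j+\delta_j}=\int_0^\infty\E\,\delta(Z_s)\,ds .\qedhere
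\]
\end{proof}

We arrive at the basic inequality
\begin{equation}
\Phi(W):=\bar h(W)-k\ln(d/k)\ \ge\ 0, \label{BASIC}
\end{equation}
where we set $\Phi(0)=0$. Lemma \ref{BASES} can also be applied to the dual matroid, which has the same number of bases. If the original matroid has $n$ elements and rank $k\ge0.9\,n$, this gives
\begin{equation}
\ln\N\ge(n-k)\ln10 . \label{DUAL}
\end{equation}

\section{Near the case of equality}

Equality holds in (\ref{BASIC}) for the subfields $K^A$, and we shall need a little room. By (\ref{FIXED}), a small extra weight on the exponent $j=1$ creates this room for the subfields. In this section we show that it does so for every $F$-subspace that is not almost all of $K$.

\subsection{Exact and approximate symmetries}

\begin{lemma}\label{EIGEN}
Let $W\neq0$, $\tau\in\Gamma$ and $\lambda\in K^*$.
\begin{enumerate}
\item[(i)] If $\tau y=\lambda y$ for all $y\in W$, then $\Phi(W)\ge k\ln\cosh(2\hgt\lambda)$.
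\item[(ii)] Suppose that the kernel $W_1$ and the image $W'$ of $\tau-\lambda$ on $W$ are both nonzero, and let $k'=\dim W'$. Then
\[
\Phi(W)\ge\Phi(W_1)+k'\big(\ln(k/4k')-2\hgt\lambda\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $0\ne x\in W$ and let $A$ be the group generated by $\tau$. Then $W=xW_0$ with $W_0\subset K^A$. Each minor $p_S$ equals $\prod_{\sigma\in S}\sigma x$ times a minor of $W_0$, and up to sign the latter depends only on the cosets $\sigma A$. A basis of the matroid therefore consists of $k$ suitable cosets and an arbitrary element in each.

Let $M_v$ be the mean of $|\alpha x|_v^2$ over $\alpha\in A$ if $v$ is infinite, and the maximum if $v$ is finite. We first sum, or maximize, over the choice inside each coset. Then we repeat the proof of (\ref{AMGM}) for the choice of the cosets. Since $\sum_vn_v\ln M_v$ is unchanged when $x$ is replaced by a conjugate, we obtain
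\[
\bar h(W)\ge\ln\N(W)+k\sum_vn_v\ln M_v .
\]
By the product formula we may subtract from each $\ln M_v$ the mean over $\alpha$ of $\ln|\alpha x\cdot\alpha\tau x|_v$. At a finite place the difference is at least the mean of $\big|\ln|\alpha\lambda|_v\big|$. At an infinite place $M_v$ is the mean of $(|\alpha x|_v^2+|\alpha\tau x|_v^2)/2$, so by concavity of the logarithm the difference is at least the mean of $\ln\cosh\ln|\alpha\lambda|_v$.

Split $2\hgt\lambda=\sum_vn_v\big|\ln|\lambda|_v\big|$ into its finite part $z_f$ and its infinite part $z_\infty$. The function $\ln\cosh$ is even, convex and $1$-Lipschitz, so
\[
\sum_vn_v\ln M_v\ge z_f+\ln\cosh z_\infty\ge\ln\cosh(2\hgt\lambda).
\]
Lemma \ref{BASES} completes the proof of (i).

(ii) Extend a basis of $W_1$ to a basis of $W$, and use the images of the added vectors as a basis of $W'$. Fix $v$, and embed $W$ in $K_v^\Gamma$ by $x\mapsto(\sigma x)_\sigma$. Let $c_\sigma=\sigma\lambda$ if $|\sigma\lambda|_v>1$, and $c_\sigma=1$ otherwise. The operator
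\[
(T_vf)(\sigma)=\big(f(\sigma\tau)-\sigma(\lambda)f(\sigma)\big)/c_\sigma
\]
annihilates $W_1$. Its norm is at most $2$ at infinite places and at most $1$ at finite places. By passing to an orthonormal basis of the span of $W$ that extends one of the span of $W_1$, we see that
\[
\|p(W)\|_v\ge\|T_v\|^{-k'}\,\|p(W_1)\|_v\,\Big\|\Big(p_S(W')\prod_{\sigma\in S}c_\sigma^{-1}\Big)_S\Big\|_v .
\]
We bound the last factor by the geometric mean over the bases of $W'$, as in (\ref{AMGM}), and sum over $v$. This gives
\[
\bar h(W)\ge\bar h(W_1)+\ln\N(W')-k'(\ln4+2\hgt\lambda).
\]
It remains to use $\ln\N(W')\ge k'\ln(d/k')$ and $\dim W_1\le k$.
\end{proof}

For $W\neq0$, let $A(W)$ be the set of $\tau\in\Gamma$ for which $\tau y/y$ is constant on $W\setminus\{0\}$. It is a subgroup, and $W\subset xK^{A(W)}$ for every nonzero $x\in W$. The next lemma says that a subspace with small $\Phi$ either fills most of this space or has a further approximate symmetry. It is proved in the appendix.

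\begin{lemma}\label{STAB}
There is an absolute constant $\eta>0$ with the following property. If $\Phi(W)\le\eta k$ and $|A(W)|\le0.9\,d/k$, there are $\tau\notin A(W)$ and $\lambda\in K^*$ such that $\dim(\tau-\lambda)W\le k/100$.
\end{lemma}

\subsection{A strict inequality}

We call a probability distribution on the standard ideals \emph{tilted} if, for each $i$, the law of $j_i$ is the sum of three measures:
\begin{itemize}
\item a multiple of the uniform measure;
\item a mass between $\theta/2$ and $2\theta$ at the point $j_i=1$;
\item a measure of mass at most $\theta/4$.
\end{itemize}
For such a distribution put $B(W)=\E\sum_ib_i(W,j_i)$, so that $\E h_\fa=\bar h+B$. The uniform part does not contribute to $B$. By (\ref{LIP}), for $W_1\subset W$,
\begin{equation}
|B(W)-B(W_1)|\le\omega(k-k_1),\qquad\omega=9\theta m\ln X=o(1). \label{BLIP}
\end{equation}
If $1\ne A\subset H$, then some $a_i$ is at least $m^4$. So (\ref{FIXED}) gives
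\begin{equation}
B(K^A)\ge\frac\theta4\sum_ib_i(K^A,1)\ge m^{-18}\dim K^A . \label{BFIX}
\end{equation}

\begin{prop}\label{STRICT}
For a tilted distribution and every $F$-subspace $W\subset K$ with $k<0.9\,d$,
\[
\Phi(W)+B(W)\ge m^{-18}k .
\]
\end{prop}

\begin{proof}
Let $W$ be a counterexample of minimal dimension. Then $W\ne0$, and $\Phi(W)\le(\omega+m^{-18})k=o(k)$. Put $A=A(W)$ and fix $0\ne x\in W$. Since $Fx\subset W$, the group $A$ fixes $F$, that is, $A\subset H$.

By Lemma \ref{EIGEN}(i) and the height bound for abelian fields, $\tau x/x$ is a root of unity for every $\tau\in A$. These numbers form a cocycle of $A$ with values in a group of order $2Q$, which is coprime to $|A|$. The cocycle is therefore a coboundary. So $W\subset\zeta K^A$ for a root of unity $\zeta\in K$. Let $n=d/|A|$ be the dimension of $K^A$. There are two cases.

\emph{Case $k>0.9\,n$.} Here $A\neq1$. The number $\N(W)$ is $|A|^k$ times the number of bases of a transitive matroid of rank $k$ on $\Gamma/A$. From (\ref{AMGM}) and (\ref{DUAL}),
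\[
\Phi(W)\ge(n-k)\ln10-k\ln(n/k)\ge n-k .
\]
From (\ref{BLIP}) and (\ref{BFIX}), $B(W)\ge m^{-18}n-\omega(n-k)$. Thus $W$ is not a counterexample.

\emph{Case $k\le0.9\,n$.} Take $\tau,\lambda$ from Lemma \ref{STAB}, and let $W_1$ and $k'$ be as in Lemma \ref{EIGEN}(ii). We have $1\le k'\le k/100$. For $\alpha\in F^*$, the subspaces $W_1$ and $\alpha^{-1}W_1$ of $W$ have a common nonzero vector, which forces $\tau\alpha=\alpha$. So $\tau\in H$ and $W_1$ is an $F$-subspace.

If $\hgt\lambda\ge1$, the two parts of Lemma \ref{EIGEN} give
\[
\Phi(W)\ge0.99\,k\,(2\hgt\lambda-\ln2)-0.02\,k\hgt\lambda\ge k,
\]
which is impossible. Hence $\hgt\lambda<1$ and
\[
\Phi(W)\ge\Phi(W_1)+k'(\ln25-2)\ge\Phi(W_1)+k' .
\]
In view of (\ref{BLIP}), $W_1$ is a smaller counterexample. This is a contradiction.
\end{proof}

\section{The construction of the lattice}

\subsection{A difficulty}

We want to use the permutation lattice $\PP_i=\Z[u]/(u^{q_i}-1)$ of $G_i$. The map $u\mapsto(\zeta_i,1)$ embeds it in $\Z[\zeta_i]\oplus\Z$ with index $q_i$. Thus it glues a trivial representation to the standard ideal with exponent $0$. This ideal contains very short vectors, such as $1$, and by itself it badly violates an inequality like (\ref{BASIC}). Most of the damage is repaired by pairing it with the ideal of exponent
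\[
l_i=\lceil(q_i-1)/\ln q_i\rceil .
\]
For $J\subset[m]$, let $h^J(W)$ be the average of $h_\fa(W)$ when $j_i$ is uniform on $\{0,l_i\}$ for $i\in J$ and uniform on $\{0,\dots,q_i-2\}$ for $i\notin J$.

\begin{lemma}\label{PAIR}
For every $\Q$-subspace $W\subset K$ of dimension $k\ge1$,
\[
h^J(W)\ge k\ln(d/k)-k\,|J|\,(2+\ln\ln X).
\]
The same holds in $K_I$ when $J$ is disjoint from $I$.
\end{lemma}

\begin{proof}
We use induction on $|J|$, for all the fields at once. The case $J=\emptyset$ is (\ref{BASIC}). Take $i\in J$, drop the index $i$, and write the field as $K'\otimes\Q(\zeta)$ with $\dim K'=d'$.

Every element is uniquely of the form $y=\sum_{a\in\F_q}f(a)\zeta^a$ with $f(a)\in K'$ and $\sum_af(a)=0$. We rescale the quadratic form to $|y|^2=\sum_a|f(a)|^2$. Then $\Z[\zeta]$ has Gram determinant $1/q$. For a standard ideal $\fa'$ of $K'$ and $\fa=\fa'\otimes\Z[\zeta]$, it follows that
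\[
h_\fa(W)\ge\Delta(\fa,W)-\frac k{d'}\Delta(\fa',K').
\]

For any $a_0$ we can write $y=\sum_{a\ne a_0}c_a\zeta^a$ with $c_a=f(a)-f(a_0)$, and $y\in\fa$ exactly when all $c_a\in\fa'$. The average over $a_0$ of the form $\sum_a|c_a|^2$ is $2|y|^2$. So for some $a_0$ its trace on $W$ is at most $2k$, and its determinant on $W$ is at most $2^k$. We switch to this form, at a cost of $k\ln2$.

Put $W_0=W$. If $W_r\neq0$, let $s_r$ be the number of coordinates $c_a$ that do not vanish identically on $W_r$. Their squared Hilbert--Schmidt norms on $W_r$ add up to $\dim W_r$, so one of them is at most $k/s_r$. Let $W_{r+1}\subset W_r$ be the kernel of that coordinate, let $U_r\subset K'$ be its image, and put $k_r=\dim U_r$. These choices do not depend on $\fa'$.

The coordinate maps $\fa\cap W_r$ into $\fa'\cap U_r$. The product of its $k_r$ nonzero squared singular values is at most $(k/s_rk_r)^{k_r}$. Hence
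\[
h_\fa(W)\ge-k\ln2+\sum_r\Big(h_{\fa'}(U_r)+k_r\ln\frac{s_rk_r}k\Big).
\]
We average over $\fa'$ and apply the induction hypothesis to each $U_r$. Then we add the effect of the exponent $l$, which has weight $1/2$ in (\ref{IDEAL}). The result is
\begin{align}
h^J(W)\ge{}&k\ln\frac{d'}{2k}-k(|J|-1)(2+\ln\ln X)\nonumber\\
&+\sum_rk_r\ln s_r+\nu_i(W,l)\ln q-\frac{kl\ln q}{q-1}. \label{STEP}
\end{align}

The $s_r$ decrease. Let $k_*$ be the dimension of the first $W_r$ with $s_r\le l$, or $k_*=0$ if there is none. Then $\sum_rk_r\ln s_r\ge k\ln l-k_*\ln q$. If an integral element of this $W_r$ is divisible by $\pi^l$, then $\sum_ac_aa^j\equiv0\pmod q$ for $0\le j<l$. At most $l$ of the $c_a$ are nonzero, so by the Vandermonde determinant they are all divisible by $q$. Therefore $\nu_i(W,l)\ge k_*$.

The second line of (\ref{STEP}) is thus at least $k\big(\ln(q-1)-\ln\ln q-1-o(1)\big)$. Since $1+\ln2<2$, the induction is complete.
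\end{proof}

The loss per prime is only of order $\ln\ln X$, while gluing will give us room of order $\ln X$.

\subsection{The lattice}

For $J\subset[m]$ define the $G$-lattice
\[
M_J=\bigotimes_{i\in J}\Big(\PP_i\oplus\pi_i^{l_i}\Z[\zeta_i]\Big)\ \otimes\ \bigotimes_{i\notin J}\Big(\bigoplus_{j=0}^{q_i-2}\pi_i^j\Z[\zeta_i]\Big).
\]
Its rank is at most $d^2$. Rationally it is a sum of copies of the $K_I$ with $I\subset J$, and the copies of $K_I$ make up a fraction
\begin{equation}
\prod_{i\in I}\frac1{2q_i-1}\ \prod_{i\in J\setminus I}\frac{2q_i-2}{2q_i-1} \label{FRAC}
\end{equation}
of its dimension. The second product is $1-o(1)$. For $J\ne\emptyset$ we introduce the weights
\[
w_J=\theta\,(0.99)^{|J|}\Big/\binom m{|J|},
\]
whose sum is at most $99\,\theta$. Let $L$ be the direct sum of
\begin{itemize}
\item $\lfloor w_JD/\rk M_J\rfloor$ copies of $M_J$ for each $J\neq\emptyset$;
\item $\lfloor\theta D/d\rfloor$ copies of the ideal $\pi_1\cdots\pi_m\OO$;
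\item as many copies of $M_\emptyset$ as possible without exceeding rank $D$;
\item fewer than $d^2$ copies of the trivial lattice $\Z$, to bring the rank to $D$.
\end{itemize}
By (\ref{SIZES}), each rounding changes a multiplicity by a factor $1-o(1)$, uniformly in $J$. We write
\[
\V=L\otimes\Q=\bigoplus_IK_I^{n_I},\qquad f_I=n_Id_I/D .
\]
For $I\neq\emptyset$ the copies of $M_I$ alone give $f_I\ge\frac12\theta(3m)^{-|I|}/Q_I$. Also $\sum_{I\ni i}f_I\le1/q_i$ for each $i$. Consequently, for all $I$ in the last inequality and all $I\ne\emptyset$ in the first,
\begin{equation}
f_I\ge Q_I^{-6/5},\qquad 1-f_\emptyset\le\sum_{I'}f_{I'}\ln Q_{I'}=o(m^{-18}),\qquad n_I\ge D^{0.98}. \label{FI}
\end{equation}

We also need two unglued versions of $L$ inside $\V$. To get $L^-$, replace every $\PP_i$ by $\Z[\zeta_i]\oplus q_i\Z$. To get $L^+$, replace it by $\pi_i\Z[\zeta_i]\oplus\Z$. Each $L^\pm$ is a direct sum of lattices $L_I^\pm\subset K_I^{n_I}$, and $L_I^\pm$ is a sum of $n_I$ integer multiples of standard ideals. Let $h_I^\pm$ be the average of $h_\fa$ over these $n_I$ ideals.

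We make the summands $K_I^{n_I}$ orthogonal, and give each a positive multiple of the sum of the trace forms. This metric is $G$-invariant. Let $\ell_I^\pm$ be the logarithm of the Gram determinant of $L_I^\pm$, divided by its rank. We choose the multiples so that
\begin{equation}
\ell_I^-=\tfrac32\ln Q_I\quad(I\ne\emptyset),\qquad\sum_If_I\ell_I^-=0 . \label{SCALE}
\end{equation}
By (\ref{FI}), $\ell_\emptyset^-=o(m^{-18})$. In passing from $L_I^-$ to $L_I^+$, each summand is divided by $Q_I$ and multiplied by some distinct $\pi_i$. The only exceptions are the padding copies of $\Z$, which are a fraction at most $D^{-0.97}$ of the summands for $I=[m]$. Hence, for every $I$,
\begin{equation}
\ell_I^+\le-\tfrac12\ln Q_I+o(1). \label{PLUS}
\end{equation}

The weights were chosen to have two properties.
\begin{itemize}
\item The distribution of the ideals in $L_\emptyset^\pm$ is tilted. Indeed the $M_J$ with $i\notin J$ give a uniform $j_i$, the copies of $\pi_1\cdots\pi_m\OO$ give a mass $\theta(1+o(1))$ at $j_i=1$, and
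\[
\sum_{J\ni i}w_J=\frac\theta m\sum_{r\le m}r\,(0.99)^r=O(\theta/m).
\]
\item For $I\neq\emptyset$, the function $h_I^-$ is an average of the $h^{J\setminus I}$ over $J\supset I$, with weights proportional to $w_J$ up to a factor $1+o(1)$. The sum of the $w_J$ with $|J\setminus I|=r$ is proportional to $(0.99)^r\binom{r+|I|}{r}$. This is a negative binomial law truncated from above, so its mean is at most $99(|I|+1)$. Lemma \ref{PAIR} then gives, for $W\subset K_I$ of dimension $k\ge1$,
\begin{equation}
h_I^-(W)\ge k\ln(d_I/k)-k\,O(|I|\ln\ln X). \label{SPECIAL}
\end{equation}
\end{itemize}

\subsection{The crucial inequality}

A \emph{type} is a family $W=(W_I)$, where $W_I$ is an $F_I$-subspace of $K_I$. We write
\[
k_I=\dim W_I,\qquad\V_W=\bigoplus_IW_I^{n_I},\qquad D_W=\dim\V_W=\sum_In_Ik_I .
\]
The type is \emph{full} if $D_W=D$ and \emph{degenerate} if $0<D_W<D$.

\begin{prop}\label{MAIN}
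The lattice $L$ has unit covolume, and for every degenerate type
\[
\Delta(L,\V_W)\ge D_W\ln\frac D{D_W}+m^{-19}\min(D_W,\,D-D_W).
\]
\end{prop}

\begin{proof}
Fix $i$ and split $\V=\V'\oplus\V''$ according to whether $i\in I$ or $i\notin I$. The space $\V_W$ splits in the same way. For any lattice $\Lambda$ in $\V$, the Gram determinant of $\Lambda\cap\V_W$ is the product of that of its intersection with $\V'$ and that of its projection to $\V''$. So $\Delta(\Lambda,\V_W)$ does not increase if $\Lambda$ is replaced by the direct sum of $\Lambda\cap\V'$ and the projection of $\Lambda$ to $\V''$. The covolume of $\Lambda$ does not change.

Doing this for each $i$ turns $L$ into $L^-$. With the roles of $\V'$ and $\V''$ exchanged, it turns $L$ into $L^+$. By (\ref{SCALE}) all three lattices have unit covolume, and
\begin{equation}
\Delta(L,\V_W)\ge\Delta(L^\pm,\V_W)=\sum_In_I\big(k_I\ell_I^\pm+h_I^\pm(W_I)\big). \label{TWO}
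\end{equation}

\emph{Case $k_\emptyset<0.9\,d$.} We use $L^-$ and consider the terms with $k_I>0$. For $I\neq\emptyset$, equations (\ref{FI}), (\ref{SCALE}) and (\ref{SPECIAL}) give
\[
\ell_I^-+\frac{h_I^-(W_I)}{k_I}\ge\ln\frac{d_I}{f_Ik_I}+\frac3{10}\ln Q_I-O(|I|\ln\ln X)\ge\ln\frac{d_I}{f_Ik_I}+1 .
\]
For $I=\emptyset$, Proposition \ref{STRICT} gives the same final bound with $m^{-19}$ in place of $1$, because $\ell_\emptyset^-$ and $\ln f_\emptyset$ are $o(m^{-18})$. Since $d_I/(f_Ik_I)=D/(n_Ik_I)\ge D/D_W$, the claim follows by summing.

\emph{Case $k_\emptyset\ge0.9\,d$.} We use $L^+$. As $\sum_In_Id_I\ell_I^+=0$, the right side of (\ref{TWO}) equals
\[
\sum_In_I\big(-(d_I-k_I)\ell_I^++h_I^+(W_I)\big).
\]
For $I\neq\emptyset$ the bracket is at least $2(d_I-k_I)$, by (\ref{SEMI}) and (\ref{PLUS}). For $I=\emptyset$ it is at least $(\ln10-o(1))(d-k_\emptyset)$, by (\ref{AMGM}), (\ref{DUAL}), (\ref{BLIP}) and (\ref{PLUS}). Hence $\Delta(L,\V_W)\ge2(D-D_W)$. This suffices, since $D_W\ln(D/D_W)\le D-D_W$.
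\end{proof}

\subsection{The size of the gain}

The commutant of $G$ on $\V$ has dimension $\sum_In_I^2\,2^{m-|I|}$, and it also has dimension $|G|^{-1}\sum_g(\Tr g)^2$. So the quantity (\ref{OMEGA}) is
\[
\Omega=\sum_If_I^2\ \prod_{i\in I}q_it_i\ \prod_{i\notin I}\frac{q_i}{q_i-1}.
\]
We bound $f_I$ from below by keeping only the copies of $M_{[m]}$. With (\ref{FRAC}) the sum factorizes:
\begin{equation}
\Omega\ge\frac{w_{[m]}^2}2\prod_i\frac{\frac12q_i(q_i-1)+4q_i(q_i-1)}{(2q_i-1)^2}\ge\frac1{3m^4}\Big(0.99^2\cdot\frac98\Big)^m\ge1.101^m . \label{GAIN}
\end{equation}

\section{From the lattice to the packing}

\subsection{The average over the ensemble}

Write $K_I^{n_I}=K_I\otimes_{F_I}F_I^{n_I}$. For each $I$ draw an independent adelic matrix as in (\ref{ROG}), with $E=F_I$ and $n=n_I$. Together these matrices form an adelic transformation $g=(g_\infty,g_{\rm fin})$ of $\V$ that commutes with $G$. The set
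\[
\Lambda=\{xg_\infty:\ x\in\V,\ xg_{\rm fin}\in L\otimes\widehat\Z\}
\]
is a random $G$-invariant lattice of unit covolume in $\V\otimes\mathbb R\simeq\mathbb R^D$.

The type of $x$, and of $xg_\infty$, is defined by letting $W_I$ be the $F_I$-span of the $n_I$ coordinates of $x$ in $K_I$. A point of full type has an orbit of size $|G|$, because $G$ acts faithfully and $F$-linearly on $K$.

Once an $F_I$-basis of each $W_I$ is chosen, a vector of type $W$ is the same as a choice, for each $I$, of $\dim_{F_I}W_I<n_I$ independent vectors in $F_I^{n_I}$. We apply (\ref{ROG}) for each $I$ with $W_I\ne0$, to the product of a function $\varphi\ge0$ on $\mathbb R^D$ and the indicator of $L\otimes\widehat\Z$. We get
\begin{equation}
\E\sum_{x\in\Lambda\text{ of type }W}\varphi(x)=e^{-\Delta(L,\V_W)/2}\int_{\V_W\otimes\mathbb R}\varphi . \label{MEAN}
\end{equation}
For the full type the right side is simply $\int\varphi$.

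Define $R_0$ by $V_D(R_0)=1/100$, and put $R_1=R_0(1-D^{-0.45})^{-1/2}$. Then $V_D(R_1)\le\exp(D^{0.55})$ and $2\pi eR_1^2=D+O(D^{0.55})$.

\begin{lemma}\label{DEG}
The expected number of points of $\Lambda$ of degenerate type in the ball of radius $R_1$ is $o(1)$.
\end{lemma}

\begin{proof}
Put $\Psi(W)=\Delta(L,\V_W)-D_W\ln(D/D_W)$. Since $V_k(R)\le(2\pi eR^2/k)^{k/2}$, equation (\ref{MEAN}) bounds the contribution of the type $W$ by
\[
\exp\big(-\Psi(W)/2+O(D^{0.55})\big).
\]
To count the types, let $\xi(W)=\sum_I\Delta(\OO_I,W_I)$, computed with the trace forms. Each term is nonnegative, and nonzero elements of $\OO_I$ have length at least $1$. By Minkowski's second theorem, $W_I$ is spanned by at most $d$ elements of $\OO_I$ of length at most $d^de^{\xi(W)}$. So the number of types with $\xi(W)\le z$ is at most
\[
(3d^de^z)^{2^md^2}\le\exp\big(D^{0.02}(z+1)\big).
\]
Proposition \ref{MAIN} and (\ref{FI}) give $\Psi(W)\ge D^{0.97}$. Moreover $h_\fa(W_I)\ge\Delta(\OO_I,W_I)-3k_I\ln Q$, so (\ref{TWO}) gives $\Psi(W)\ge D^{0.98}\xi(W)-O(D\ln D)$. We use the first bound if $\xi(W)\le D^{0.1}$ and the second otherwise. In both cases $\Psi(W)\ge D^{0.8}(\xi(W)+1)$, and the sum over the types tends to zero.
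\end{proof}

\subsection{A Gaussian deformation}

We now deform the metric. The idea is Klartag's \cite{KLARTAG}, in the invariant form of \cite{AGZ}. Since we can afford to lose a power of $\ln D$, we replace his stochastic process by a single Gaussian step and the Khatri--\v Sid\'ak inequality. This use of the inequality is familiar from discrepancy theory \cite{GIANN}.

Let $\mathcal S$ be the space of symmetric matrices that commute with $G$, with the Hilbert--Schmidt norm. Since $|G|$ is odd, $\sum_g\Tr g^2=\sum_g\Tr g\ge0$. Thus
\[
N:=\dim\mathcal S=\frac1{2|G|}\sum_{g\in G}\big((\Tr g)^2+\Tr g^2\big)\ge\frac{\Omega D^2}{2|G|}\ge\tfrac12D^{1.99}.
\]
For a unit vector $u$, the orthogonal projection of $uu^T$ on $\mathcal S$ is its average over $G$. Its squared norm is $\beta(u)=|G|^{-1}\sum_g\langle u,gu\rangle^2$.

We call $u$ \emph{typical} if $|\langle u,gu\rangle-\Tr g/D|\le D^{-1/5}$ for all $g\in G$. The other directions have measure $O(|G|\exp(-c'D^{0.6}))$. For typical $u$,
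\begin{equation}
\beta(u)\le\frac\Omega{|G|}+2D^{-1/5}\le\frac{2N}{D^2}\big(1+2D^{-0.19}\big). \label{BETA}
\end{equation}

Put
\[
s=\ln\frac{\Omega D^2}{\ln^4D},\qquad y(x)=D\ln\frac{|x|}{R_0},\qquad\varphi(x)=\exp\Big(-\frac{y(x)^2}{4(s+1)}\Big).
\]
Here $\ln D\le s\le3\ln D$. The volume element is $e^ydy/100$, so $\int\varphi=O(\sqrt s\,e^s)$. By (\ref{MEAN}), Lemma \ref{DEG} and Markov's inequality, we can fix a lattice $\Lambda$ of the ensemble with the following properties:
\begin{itemize}
\item every $x\in\Lambda$ with $0<|x|\le R_1$ has full type, has a typical direction, and satisfies $y(x)\ge1$;
\item the sum of $\varphi$ over these points is $O(\sqrt s\,e^s)$.
\end{itemize}
Indeed the first property fails with probability at most $e/100+o(1)$. The sum over the points of full type exceeds twice its mean with probability at most $1/2$.

Let $T$ be a centered Gaussian matrix in $\mathcal S$, with variance $4s/N$ in every direction. Then $\langle Tu,u\rangle$ has variance $4s\beta(u)/N$. We impose two families of symmetric slab conditions.

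The first family is $|\langle Tu,u\rangle|\le\frac12D^{-0.45}$, for $u$ in a $1/4$-net of the sphere with at most $9^D$ points. These conditions imply $\|T\|_{\rm op}\le D^{-0.45}$. Each fails with probability at most $\exp(-D^{1.05})$, so the product of their probabilities is at least $1/2$.

The second family is
\[
|\langle Tx,x\rangle|\le|x|^2-R_0^2,\qquad x\in\Lambda,\quad0<|x|\le R_1 .
\]
After division by $|x|^2$, the right side is $1-e^{-2y/D}=(2y/D)(1-O(D^{-0.45}))$. By (\ref{BETA}) this is at least $y/\sqrt{2(s+1)}$ standard deviations. So the condition fails with probability at most $\varphi(x)$. Since $y\ge1$, we have $-\ln(1-\varphi(x))=O(s\,\varphi(x))$. The $|G|$ points of an orbit give the same condition, and we keep one of them.

By the Khatri--\v Sid\'ak inequality, all the conditions hold together with probability at least
\[
\tfrac12\exp\Big(-O\big(s^{3/2}e^s/|G|\big)\Big)\ge\tfrac12\exp\big(-O(N/s^{5/2})\big)>\exp(-N/s^2).
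\]
By the chi-square bound, some $T$ satisfying them has $\Tr T^2\ge(4s/N)(N-2N/s)=4s-8$. The matrix $-T$ satisfies them too, and
\[
\ln\det(1+T)+\ln\det(1-T)\le-\Tr T^2 .
\]
Choosing the sign suitably, we have $\det(1+T)\le e^{4-2s}$.

The lattice $(1+T)^{1/2}\Lambda$ has covolume at most $e^{2-s}$ and no nonzero vector shorter than $R_0$. For $|x|\le R_1$ this follows from the second family of conditions, and for $|x|>R_1$ from the first. After rescaling to unit covolume and using (\ref{GAIN}), we find
\[
V_D(\R_M)\ge\frac{e^{s-2}}{100}=\frac{\Omega D^2}{100\,e^2\ln^4D}\ge1.1^m\,D^2 .
\]
Since $(\ln1.1)/4000>1/50000$, the theorem is proved. \qed

\section{A comparison with the Poisson approximation}

\subsection{The probability of an empty ball}

Let $P(0,R)$ be the probability that a lattice drawn from Siegel's measure has no nonzero point in the ball of radius $R$. The sum of the leading terms of Rogers' formula gives $\ln P(0,R)\approx-V_D(R)/2$ \cite{PARISI}. The Poisson law has been proved for volumes up to a constant times $D$ \cite{SCHMIDT,KLARTAGP}. Parisi noted that it must fail at exponentially large volumes, where $P(0,R)=0$. The next statement shows that it fails much earlier, and in the opposite direction.

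\begin{prop}\label{HOLE}
For large $D$, if $V_D(R)\le V_D(\R_M)/e$, then $\ln P(0,R)\ge-3D^2\ln D$.
\end{prop}

\begin{proof}
Let $\Lambda$ be a densest lattice, with successive minima $\lambda_1=\R_M,\lambda_2,\dots,\lambda_D$. Since $V_D(\lambda_1)\ge1$, Minkowski's second theorem gives $\prod_i(\lambda_i/\lambda_1)\le2^D$. A linear map of $\Lambda$ to itself is determined by the images of independent vectors of lengths $\lambda_i$. So at most $\prod_i(5\lambda_i/\lambda_1)^D\le10^{D^2}$ such maps have norm at most $2$.

Let $\mathcal U$ be the set of matrices $M/(\det M)^{1/D}$, where all entries of $M-1$ are at most $1/(10D^2)$ in absolute value. For $g\in\mathcal U$ we have $\|g^{\pm1}\|<e^{1/D}$. Hence $g\Lambda$ has no nonzero point in the ball of radius $R$, and each lattice arises from at most $10^{D^2}$ elements of $\mathcal U$.

Normalize Haar measure by the Lebesgue measure of the cone joining a set of unimodular matrices to the origin. The space of lattices then has measure $\zeta(2)\cdots\zeta(D)/D<1$ \cite{SIEGEL}. The cone over $\mathcal U$ contains all the matrices $M/2$, so its measure is at least $(10D^2)^{-D^2}$. Therefore $P(0,R)\ge(100D^2)^{-D^2}$.
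\end{proof}

Together with the theorem, this gives $|\ln P(0,R)|=o(V_D(R))$ whenever $V_D(R)/(D^2\ln D)\to\infty$ and $V_D(R)\le D^{2+c/\ln\ln D}/e$. In this range the leading term does not even give the order of magnitude of $\ln P(0,R)$. Any identification of $\ln P(0,R)$ with the entropy of a hard sphere liquid, such as those considered in \cite{PARISI}, has to respect this restriction.

\subsection{Open problems}

Each prime $q_i$ contributes a constant factor to $\Omega$ and multiplies the order of the group by about $q_i^2/2$. The primes have to be distinct, and this is the origin of the exponent $1/\ln\ln D$. It would be interesting to know whether other groups give $V_D(\R_M)\ge D^{2+c}$ with a fixed $c>0$.

The behavior of $P(0,R)$ for volumes between $D$ and $D^2\ln D$ is not settled by our argument. The main question of \cite{PARISI}, the limit of $V_D(\R_M)^{1/D}$, also remains open.

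\section*{Appendix: how to find an approximate symmetry}

We prove Lemma \ref{STAB}. We use the process $Y_s\subset Z_s$ of section \ref{COUNT} for the matroid of $W$, with $\rho=d/k\ge1$. The tool is the Fourier expansion of a function of independent bits; see \cite{ODONNELL}. Let $\kappa>0$ be a small absolute constant and $\eta=\kappa^{15}$.

\emph{Choice of two times.} Let $g(s)$ be the probability that the identity $\id\in\Gamma$ is not in $Z_s$. By transitivity $\E|Z_s|=d(1-g(s))$, and the derivative of $\E\rk Z_s$ is $kg(s)$. Hence
\[
0\le\frac{\E\,\delta(Z_s)}k=\int_0^sg(s')\,ds'-\big(1-g(s)\big).
\]
In particular $g(s)\ge1-s$. By (\ref{AMGM}) and Lemma \ref{BASES}, the integral of $\E\,\delta(Z_s)/k$ is at most $\eta$. So there is $\epsilon\in[\kappa^5,2\kappa^5]$ with $\E\,\delta(Z_\epsilon)\le\epsilon^2k$, and then
\[
1-g(\epsilon)\ge\epsilon-2\epsilon^2 .
\]
By the mean value theorem there is also $s\in[\kappa^2,\kappa]$ with $-g'(s)\le1/(1-\kappa)$. We fix these $\epsilon$ and $s$.

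\emph{An element with large influence.} For $\tau\in\Gamma$, let $u_\tau$ be the probability that $\id$ is not in $Z_s$ but is in the closure of $Z_s\cup\{\tau\}$. Elements arrive at rate $1/\rho$, so
\begin{equation}
\sum_\tau u_\tau=-\rho g'(s)\le(1+O(\kappa))\rho . \label{FIRST}
\end{equation}
Let $f$ be the indicator of the event $\id\notin Z_s$. It is a function of the independent bits $[\tau\in Y_s]$, each of mean $1-e^{-s/\rho}$. Expand it in products of the centered and normalized bits. The square of the coefficient of the single bit $\tau$ is $(e^{s/\rho}-1)u_\tau^2$.

The correlation $r$ between the bits $[\tau\in Y_s]$ and $[\tau\in Y_\epsilon]$ satisfies
\[
r^2=\frac{e^{\epsilon/\rho}-1}{e^{s/\rho}-1}\le\frac\epsilon s .
\]
Taking the conditional expectation given $Y_\epsilon$ multiplies each coefficient of degree $j$ by $r^j$. Therefore
\[
\operatorname{Var}\E[f\mid Y_\epsilon]\le(e^{\epsilon/\rho}-1)\sum_\tau u_\tau^2+\frac{\epsilon^2}{s^2}.
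\]
On the other hand $\E[f\mid Y_\epsilon]$ has mean $g(s)$, and it vanishes when $\id\in Z_\epsilon$. So its variance is at least $(1-g(\epsilon))g(s)^2\ge\epsilon(1-O(\kappa))$. Since $\epsilon/s^2\le2\kappa$, we conclude that
\begin{equation}
\sum_\tau u_\tau^2\ge(1-O(\kappa))\rho . \label{SECOND}
\end{equation}
For small $\kappa$, (\ref{FIRST}) and (\ref{SECOND}) give $\sum_\tau(2u_\tau^2-u_\tau)>0.9\,\rho\ge|A(W)|$. Each term of the sum is at most $1$. So there is $\tau\notin A(W)$ with $u_\tau>1/2$.

\emph{The multiplier.} On the event that defines $u_\tau$, there is a unique $\lambda(Z_s)\in K^*$ such that the form $\tau-\lambda(Z_s)\,\id$ lies in the linear span of $Z_s$. Take two independent copies $Y_s$ and $Y_s'$. Their union is distributed as $Y_{2s}$. With probability at least $1/4-2s\ge1/5$, the event holds for both copies and $\id$ is not in the span of their union. In that case the two multipliers are equal. Hence there is a fixed $\lambda\in K^*$ such that $\tau-\lambda\,\id$ lies in the span of $Z_s$ with probability at least $1/5$.

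\emph{The rank.} Applying $\sigma\in\Gamma$ to a linear relation, and using the translation invariance of the law of $Z_s$, we see that each form $\sigma\circ(\tau-\lambda)$ lies in the span of $Z_s$ with probability at least $1/5$. Let $W'=(\tau-\lambda)W$, which is nonzero because $\tau\notin A(W)$. These $d$ forms have the same linear dependencies as the forms $\sigma$ on $W'$. By (\ref{DEFECT}) for $W'$, any fraction $z$ of them has rank at least $z\dim W'$. Taking expectations,
\[
\tfrac15\dim W'\le\E\rk Z_s\le sk\le\kappa k .
\]
For $\kappa\le1/500$ this is the assertion of the lemma. \qed

\end{document}
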